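\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}
\allowdisplaybreaks[1]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\ONB}{ONB}
\DeclareMathOperator{\re}{Re}
\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\bG{\mathbb{G}}\def\bE{\mathbb{E}}
\def\sC{\mathscr{C}}\def\sD{\mathscr{D}}\def\sP{\mathscr{P}}
\def\sR{\mathscr{R}}\def\sS{\mathscr{S}}\def\sW{\mathscr{W}}
\def\cA{\mathcal{A}}\def\cF{\mathcal{F}}\def\cI{\mathcal{I}}
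\def\cK{\mathcal{K}}\def\cX{\mathcal{X}}\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\de{\delta}
\def\vep{\varepsilon}\def\vph{\varphi}\def\om{\omega}\def\si{\sigma}
\def\tN{\widetilde{N}}\def\tQ{\widetilde{Q}}\def\tM{\widetilde{M}}
\def\tal{\widetilde{\alpha}}\def\oti{\otimes}\def\one{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Classification of actions on injective factors]
{Classification of actions of amenable tensor categories and
compact groups on injective factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all actions of an amenable rigid C$^*$-tensor category on
injective factors of type II$_\infty$ or III up to cocycle conjugacy.
The invariant is the category of intertwiners on the core, equipped with
the dual flow. For infinite injective factors, this yields a complete
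invariant for the minimal actions of a compact Kac algebra with amenable
dual, and for all actions of a compact group whose crossed product is not
of type I.
\end{abstract}

\maketitle

\section{Introduction}

Masuda and Tomatsu \cite{MT3} proved that an amenable discrete Kac algebra
has only one approximately inner and centrally free action on a given
injective factor, up to cocycle conjugacy. Our aim is to remove both
hypotheses. We attach an invariant to an arbitrary action and show that
it is complete. This is done for every amenable rigid C$^*$-tensor
category.

Complete classifications are known for discrete amenable groups
\cite{KtST,Ma} and for compact abelian groups \cite{JT,KT}. For Kac
algebras, the type II$_1$ case was settled in \cite{MT1}, and Izumi
\cite{Iz} treated minimal actions of compact groups that are faithful on
the flow of weights. The results closest to ours came after \cite{MT3}.
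The memoir \cite{MT4} classifies two families of actions of amenable
discrete Kac algebras: the centrally free ones, and those having a normal
modular part and a Connes--Takesaki module. Tomatsu \cite{To}, extending
work of Popa \cite{Po95}, classified centrally free actions of amenable
tensor categories that have an invariant faithful normal state on the
center.

Theorem \ref{thm:main} assumes no freeness, no normality of the modular
part and no Connes--Takesaki module. Already the symmetric group $S_3$ has
minimal actions outside the families above (Remark \ref{rem:compare}).
For the representation category of a compact group, the algebra may
moreover have a center, with no invariant state on it. This is why
minimality can also be dropped for compact groups
(Theorem \ref{thm:compact}). We do not treat type I summands, nor algebras
with center when the dimensions in the category grow exponentially, and
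we do not describe the range of the invariant.

The proof uses no Rohlin towers or model actions, and it does not separate
the types. An isomorphism of invariants produces an equivariant bimodule
between the two cores. Amenability gives vectors in it which almost
implement an embedding, in either direction, and an Elliott type
intertwining argument turns these into an equivalence bimodule. Several
ideas are borrowed. The passage from a hypertrace to almost invariant
projections is that of Connes \cite{Co76}. The passage from completely
positive maps to unitaries is that of Haagerup \cite{Ha89}. Our bimodules
are representations of a version of the Longo--Rehren algebra \cite{LR},
or of Popa's symmetric enveloping algebra, whose ideal structure was
related to amenability in \cite{Po99}. Weak containment of equivariant
bimodules is studied in \cite{DD}, and is applied to the Rohlin property
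in \cite{HM}. As in \cite{MT3}, the approximate innerness of modular
automorphisms is essential.

The sections are arranged in the following way.

In \S\ref{sec:main}, we define the invariant and state the results.

In \S\ref{sec:pre}, we introduce correspondences and construct the
regular one.

In \S\ref{sec:weak}, the regular correspondence is shown to be weakly
contained in every other one.

In \S\ref{sec:folner}, we construct almost invariant projections.

In \S\ref{sec:int}, we carry out the intertwining argument and prove the
main theorem.

In \S\ref{sec:app}, we prove a lemma needed only for algebras with center,
and translate the main theorem into the language of compact Kac algebras.

\section{Notations and Main theorem}\label{sec:main}

All von Neumann algebras have separable preduals, and $\sR_0$ is the
injective factor of type II$_1$. For endomorphisms $\rho,\si$ of $N$, we
write $(\rho,\si)$ for the set of $T\in N$ with $T\rho(x)=\si(x)T$ for all
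$x\in N$. We refer to \cite{Ta} for modular theory and to \cite{NT} for
tensor categories.

\subsection{Actions of tensor categories}
Let $\sC$ be a rigid C$^*$-tensor category with simple unit $\one$ and
countable $\Irr(\sC)$. We write $XY$ for the tensor product and $d(X)$ for
the dimension. For finite sets $\cK,\cF\subset\Irr(\sC)$, put
$|\cK|=\sum_{X\in\cK}d(X)^2$, and let $\cK\cF$ be the set of simple
summands of the objects $XY$ with $X\in\cK$, $Y\in\cF$. The category is
\emph{amenable} \cite{HI} if for every $\cF$ and $\vep>0$ there is $\cK$
with $|\cK\cF\setminus\cK|<\vep|\cK|$. We say that $\sC$ has
\emph{subexponential dimension growth} if for every object $X$,
\[
\lim_{n\to\infty}\max\{d(Y)\mid Y\in\Irr(\sC),\ Y\prec X^n\}^{1/n}=1.
\]

An \emph{action} of $\sC$ on a properly infinite von Neumann algebra $N$
is a unitary tensor functor $\al\colon\sC\to\End(N)$, not necessarily
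full. It is called a cocycle action in \cite{To}. We replace $\sC$ by the
equivalent category whose objects are the finite words in a countable set
of representatives. Then $\Ob(\sC)$ is countable and every action becomes
strict:
\[
\al_{XY}=\al_X\al_Y,\qquad (T\oti1_Z)^\al=T^\al,\qquad
(1_Z\oti T)^\al=\al_Z(T^\al).
\]
We usually write $T$ for the image $T^\al$ of a morphism. Fix standard
solutions of the conjugate equations, normalized to be isometries
$R_X\in\sC(\one,\bar XX)$ and $\bar R_X\in\sC(\one,X\bar X)$. Thus
\[
\bar R_X^*\al_X(R_X)=d(X)^{-1}=R_X^*\al_{\bar X}(\bar R_X),
\]
and $\phi_X:=R_X^*\al_{\bar X}(\cdot)R_X$ is a faithful normal left
inverse of $\al_X$.

A \emph{cocycle conjugacy} from $(N,\al)$ to $(Q,\be)$ consists of an
isomorphism $\pi\colon N\to Q$ and unitaries $u_X\in Q$ such that, for
$T\in\sC(X,Y)$,
\[
\pi\al_X=\Ad u_X\circ\be_X\pi,\qquad u_{XY}=u_X\be_X(u_Y),\qquad
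\pi(T^\al)=u_YT^\be u_X^*.
\]

\subsection{The invariant}
Let $(\tN,\tau,\theta)$ be the core of $N$. It is generated by $N$ and the
unitaries $\vph^{it}$, where $\vph$ is a faithful normal positive
functional. We have $\theta_s(\vph^{it})=e^{-ist}\vph^{it}$ and
$\tau\theta_s=e^{-s}\tau$. Following Izumi \cite{Iz}, extend $\al_X$ to
$\tN$ by
\[
\tal_X(\vph^{it})=(d(X)\,\vph\circ\phi_X)^{it}.
\]
Up to composition with $\theta_{-\log d(X)}$, this is the usual embedding
of cores given by the conditional expectation $\al_X\phi_X$. So it makes
sense when $N$ is not a factor. The identities $\phi_{XY}=\phi_Y\phi_X$
and $d(X)\phi_X(aT)=d(Y)\phi_Y(Ta)$, $T\in\sC(X,Y)$, show that $\tal$ is
an action of $\sC$. It commutes with $\theta$. Its left inverse, again
written $\phi_X$, sends $x\tal_X(\vph^{it})$ to $\phi_X(x)\vph^{it}$ for
$x\in N$. Hence $\tal_X\phi_X$ is the trace preserving extension of
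$\al_X\phi_X$, and
\begin{equation}\label{eq:trace}
\tau(\tal_X(a)b)=d(X)\tau(a\phi_X(b))
\end{equation}
for integrable $a\in\tN$ and all $b\in\tN$.

\begin{defn}
The \emph{invariant} $\Inv(\al)$ is the tensor category with the objects
of $\sC$ and the morphism spaces $(\tal_X,\tal_Y)\subset\tN$, together
with the flow $\theta$ on these spaces and the functor $T\mapsto T^\al$.
Tensor products of morphisms are given by $T\oti1_Z=T$ and
$1_Z\oti T=\tal_Z(T)$.

An \emph{isomorphism} $F\colon\Inv(\al)\to\Inv(\be)$ is a family of linear
bijections $(\tal_X,\tal_Y)\to(\widetilde\be_X,\widetilde\be_Y)$ which
preserves compositions, adjoints and tensor products, commutes with
$\theta$, and sends $T^\al$ to $T^\be$.
\end{defn}

A cocycle conjugacy $(\pi,u)$ \emph{induces} the isomorphism
$F(T)=u_Y^*\widetilde\pi(T)u_X$.

\subsection{Main theorem}

\begin{thm}\label{thm:main}
Let $\sC$ be amenable. Let $\al$ and $\be$ be actions of $\sC$ on properly
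infinite injective von Neumann algebras $N$ and $Q$ without type I
summands. Assume one of the following:
\begin{enumerate}
\item[(a)] $N$ and $Q$ are factors;
\item[(b)] $\sC$ has subexponential dimension growth.
\end{enumerate}
Then $\al$ and $\be$ are cocycle conjugate if and only if
$\Inv(\al)\cong\Inv(\be)$. Moreover, every isomorphism of the invariants
is induced by a cocycle conjugacy.
\end{thm}

Let $\bG$ be a compact Kac algebra. An action $\de$ of $\bG$ on $M$ is
\emph{dominant} if $N:=M^\de$ is properly infinite and, for each finite
dimensional unitary representation $X=[X_{ij}]$, there are isometries
$V_i^X\in M$ with
\[
\sum_iV_i^XV_i^{X*}=1,\qquad \de(V_j^X)=\sum_iV_i^X\oti X_{ij}.
\]
By duality \cite{ES}, every action on a properly infinite algebra $M$ is
cocycle conjugate to a dominant one. The latter is unique up to conjugacy,
and its fixed point algebra is isomorphic to $M\rtimes\bG$. A minimal
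action with infinite fixed point algebra is itself dominant \cite{Ya}.

For dominant $\de$, the Haar expectation gives an inclusion
$\tN\subset\tM$, and $\de$ extends to an action $\widetilde\de$ on $\tM$
with fixed point algebra $\tN$. Put
\[
\cA=\tN'\cap\tM,\qquad
\mu_X(a)=[V_i^{X*}aV_j^X]_{i,j}\in M_{d(X)}(\cA)\quad(a\in\cA).
\]
Two choices of the $V_i^X$ differ by a unitary of $N$, so $\mu$ does not
depend on the choice. We set $\Inv(\de)=(\cA,\widetilde\de,\mu,\theta)$.
For a general action, $\Inv(\de)$ means the invariant of the associated
dominant action.

\begin{thm}\label{thm:compact}
Let $\bG$ be a compact Kac algebra with amenable dual. For $i=1,2$, let
$\de^i$ be an action of $\bG$ on a properly infinite injective von Neumann
algebra $M_i$ such that $M_i\rtimes\bG$ has no type I summand. Assume one
of the following:
\begin{enumerate}
\item[(a)] the crossed products are factors;
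\item[(b)] $\bG$ is a compact group.
\end{enumerate}
Then $\de^1$ and $\de^2$ are cocycle conjugate if and only if
$\Inv(\de^1)\cong\Inv(\de^2)$. If this holds and both actions are
dominant, they are conjugate.
\end{thm}

Case (a) contains every minimal action on an injective factor of type
II$_\infty$ or III. We record two further consequences.

\begin{cor}
Every action $\al$ as in Theorem \ref{thm:main} is cocycle conjugate to
$\al\oti\id_{\sR_0}$.
\end{cor}
\begin{proof}
The map $T\mapsto T\oti1$ is an isomorphism of the invariants.
\end{proof}

\begin{cor}
For $i=1,2$, let $N_i\subset M_i$ be a finite index inclusion of injective
factors of type III. Assume that the full tensor subcategory
$\sC_i\subset\End(N_i)$ generated by the dual canonical endomorphism is
amenable. The inclusions are isomorphic if and only if some unitary tensor
equivalence $\sC_1\to\sC_2$ matches their Q-systems and extends to an
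isomorphism of the invariants.
\end{cor}
\begin{proof}
By Theorem \ref{thm:main}, such an equivalence is implemented by an
isomorphism $N_1\to N_2$, and the Q-system determines the inclusion
\cite{Lo}. The converse is clear.
\end{proof}

\begin{rem}\label{rem:compare}
(1) An action of the dual of $\bG$ on an infinite factor can be regarded
as an action of $\sC=\Rep\bG$. If it is approximately inner and centrally
free, then $\tal$ fixes $Z(\tN)$ and
$(\tal_X,\tal_Y)=\sC(X,Y)\oti Z(\tN)$. Hence Theorem \ref{thm:main}
contains the uniqueness theorem of \cite{MT3} for infinite factors.

(2) Let $S_3=\Z_3\rtimes\Z_2$ act on an injective type III$_0$ factor $P$,
faithfully on the flow of weights. Then $P^{\Z_2}\subset P\rtimes\Z_3$ is
the fixed point inclusion of a minimal action of
$\widehat{\Z}_3\rtimes\Z_2\cong S_3$. The sign representation acts innerly
on the core of $P^{\Z_2}$, so the dual action is not centrally free. For
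the two dimensional representation $X$ and $z\in Z(\widetilde P)^{\Z_2}$,
we have $\mu_X(z)=\mathrm{diag}(gz,g^{-1}z)$, where $g$ generates $\Z_3$.
So there is no Connes--Takesaki module.
\end{rem}

\section{Preliminaries}\label{sec:pre}

We fix the data of Theorem \ref{thm:main} and an isomorphism $F$. We use
$F$ to identify the two invariants with one category $\sD$. In particular,
$\cZ:=\sD(\one,\one)$ is the center of both $\tN$ and $\tQ$.

\subsection{Centralizing sequences}
A sequence of unitaries $c_n\in N$ is \emph{centralizing} if
$\Ad c_n\to\id$ in $\Aut(N)$. It is then centralizing in $\tN$, because
the canonical extension $\Aut(N)\to\Aut(\tN)$ is continuous. We use three
known facts about an injective factor $N$ of type II$_\infty$ or III.
\begin{enumerate}
\item[(F1)] $N\cong N\oti\sR_0$ \cite{Co76,Ha87}.
\item[(F2)] Each $\si_r^\vph$ is approximately inner \cite{Co85,Ha87,KST}.
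\item[(F3)] Let $\rho\in\End(N)$ have finite index. Suppose that $\rho$ is
\emph{centrally trivial}, that is, $\rho(c_n)-c_n\to0$ strongly for all
centralizing sequences. Then Izumi's extension is of the form
$\widetilde\rho=\sum_iV_i\cdot V_i^*$, with finitely many isometries
$V_i\in\tN$ \cite[Theorem 4.12]{MT2}.
\end{enumerate}
By central decomposition and measurable selection, (F1) and (F2) hold for
all the algebras in Theorem \ref{thm:main}.

Let $P_X\in\tN$ be the join of the range projections of the elements of
$\sD(\one,X)$. It is fixed by $\theta$ and commutes with $\tal_X(\tN)$.

\begin{lem}\label{lem:central}
$P_X$ is the largest projection $P\in N$ such that
$(\al_X(c_n)-c_n)P\to0$ strongly for every centralizing sequence of
unitaries $c_n\in N$.
\end{lem}
\begin{proof}
The largest such projection $P$ exists and commutes with $\al_X(N)$. For
$V\in\sD(\one,X)$ we have $(\al_X(c_n)-c_n)V=[V,c_n]\to0$. Thus
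$P_X\le P$.

Assume (a). A unitary tensor functor from an amenable category to a
category with simple unit preserves dimensions \cite[\S2.7]{NT}. So
$\phi_X$ is the standard left inverse, and $\tal_X$ is Izumi's extension.
Let $s\in N$ be an isometry such that $ss^*\le P$ is minimal in
$(\al_X,\al_X)$. Then $\rho=s^*\al_X(\cdot)s$ is centrally trivial, and
$s\in(\widetilde\rho,\tal_X)$ by \cite[\S2]{Iz}. With $V_i$ as in (F3),
the elements $sV_i$ belong to $\sD(\one,X)$ and their ranges fill $ss^*$.
Hence $P\le P_X$. Case (b) is proved in \S\ref{sec:center}.
\end{proof}

\subsection{Correspondences}
A \emph{$\sD$-algebra} is a properly infinite von Neumann algebra $M$ with
the following structure:
\begin{itemize}
\item a faithful normal semifinite trace $\tau$ and a flow $\theta$ with
$\tau\theta_t=e^{-t}\tau$;
\item a faithful normal strict tensor $*$-functor $\sD\to\End(M)$ which
intertwines the flows on morphisms, and whose endomorphisms commute with
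$\theta$ and satisfy \eqref{eq:trace}.
\end{itemize}
Both $\tN$ and $\tQ$ are $\sD$-algebras. From now on we write $\al_X$,
$\phi_X$, $\theta$, $\tau$ for the structure of \emph{any} $\sD$-algebra,
and we regard morphisms of $\sD$ as its elements. An \emph{extension} of
$\sD$-algebras is a unital normal inclusion which respects $\al$, $\theta$
and the morphisms. It need not respect the traces.

Let $\Gamma$ be the monoid $\Ob(\sC)\times\R$. We abbreviate $(X,0)$ to
$X$ and $(\one,t)$ to $t$. For $\ga=(X,t)$, put
\[
\ga(x)=\al_X\theta_t(x),\qquad \ga^\dagger=e^{-t}d(X)\,\theta_{-t}\phi_X.
\]
Then $\tau(\ga(a)b)=\tau(a\ga^\dagger(b))$. In particular, $\ga$ extends
to $L^1(M)$ and $L^2(M)$.

\begin{defn}
A \emph{correspondence} between $\sD$-algebras $M_1$ and $M_2$ is a
separable normal Hilbert $M_1$-$M_2$ bimodule $H$, faithful on both sides,
with a monoid homomorphism $S\colon\Gamma\to B(H)$ which is strongly
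continuous in $t$ and satisfies:
\begin{enumerate}
\item[(C1)] $S_\ga(x\xi y)=\ga(x)(S_\ga\xi)\ga(y)$;
\item[(C2)] $T(S_X\xi)=(S_Y\xi)T$ for $T\in\sD(X,Y)$;
\item[(C3)] $W_t:=e^{t/2}S_t$ is unitary, and
$S_X^*\xi=d(X)R_X^*(S_{\bar X}\xi)R_X$.
\end{enumerate}
\end{defn}

An example is $L^2(M)$ with $S_\ga=\ga$. The conjugate $\bar H$ of a
correspondence is a correspondence. The operators
$\xi\mapsto x(S_\ga\xi)y$ span a $*$-algebra. From (C1) and (C2) we get
\begin{equation}\label{eq:span}
\xi=d(X)\,S_X(R_X^*S_{\bar X}\xi)\,\bar R_X,
\end{equation}
and (C3) then gives
\begin{equation}\label{eq:SS}
S_\ga^*(xS_\ga\xi)=\ga^\dagger(x)\xi,\qquad
S_\ga^*((S_\ga\xi)y)=\xi\ga^\dagger(y).
\end{equation}
Conversely, the second identity in \eqref{eq:SS} implies the formula for
$S_X^*$. To see this, apply $S_X^*$ to \eqref{eq:span} and use
$\phi_X(\bar R_X)=d(X)^{-1}R_X$.

\begin{lem}\label{lem:commutant}
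Let $H$ be an $M_1$-$M_2$ correspondence. Then $H\cong L^2(M_2)$ as a
right module. Under such an identification, the left action is an
embedding $\pi\colon M_1\to M_2$, and $S_\ga\zeta=u_\ga\ga(\zeta)$ for
unitaries $u_\ga\in M_2$. For $T\in\sD(X,Y)$ we have
\begin{equation}\label{eq:cocycle}
\pi\ga=\Ad u_\ga\circ\ga\pi,\qquad u_{\ga\ga'}=u_\ga\ga(u_{\ga'}),\qquad
\pi(T)=u_YTu_X^*.
\end{equation}
With the trace of $M_2$, the maps $\Ad u_\ga\circ\ga$ and the morphisms
$\pi(T)$, the algebra $\End(H_{M_2})$ is a $\sD$-algebra extending $M_1$.
Moreover $H$ is an $\End(H_{M_2})$-$M_2$ correspondence. An element of
$\End(H_{M_2})$ commuting with all $S_\ga$ is fixed by $\Gamma$.
\end{lem}
\begin{proof}
The right module is faithful and separable, and its commutant is properly
infinite. So it is isomorphic to $L^2(M_2)$. By \eqref{eq:SS}, the right
module map $\ga(\zeta)y\mapsto(S_\ga\zeta)y$ is isometric. By
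\eqref{eq:span}, it has dense domain and range. It is therefore a unitary
$u_\ga\in M_2$. Now \eqref{eq:cocycle} restates (C1), (C2) and the
multiplicativity of $S$.

Since $\pi(R_X)=u_{\bar X}\al_{\bar X}(u_X)R_X$, the new left inverse is
$\phi_X\circ\Ad u_X^*$. This gives \eqref{eq:trace} for the new structure.
The remaining assertions follow from
$S_\ga a=\Ad u_\ga(\ga(a))S_\ga$ and \eqref{eq:span}.
\end{proof}

\subsection{The regular correspondence}
By (F1), write $N=N_0\oti\sR_0$ and $Q=Q_0\oti\sR_0$ with $N_0\cong N$ and
$Q_0\cong Q$. These splittings need not respect the actions. The cores are
of type II$_\infty$. So we can fix projections $p\in\tN_0$ and
$q\in\tQ_0$, of finite trace and central support $1$, such that
\begin{equation}\label{eq:pq}
\tau(pz)=\tau(qz)\quad\mbox{for all }z\in\cZ.
\end{equation}
Put $A=p\tN p$ and $B=q\tQ q$.

The group $U(A)$ acts on $\al_Y(p)\tN\al_X(p)$ by
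$a\mapsto\al_Y(u)a\al_X(u^*)$, and it preserves $\|\cdot\|_2$. Since $p$
has central support $1$, the map $T\mapsto T\al_X(p)$ is a bijection from
$\sD(X,Y)$ onto the fixed points. So the orthogonal projection onto the
fixed points defines a map
\[
\bE\colon\al_Y(p)\tN\al_X(p)\to\sD(X,Y).
\]
By the mean ergodic theorem, there is one sequence of finite averages over
$U(A)$ which carries each $a$ strongly to $\bE(a)\al_X(p)$, for all $X$
and $Y$. Hence $\bE$ is $\sD$-bimodular, preserves positivity of matrices,
and commutes with every $\al_Z$. It is also normal.

Let $M$ be a $\sD$-algebra extending $\tQ$. Let $K_0(M)$ be the Hilbert
space spanned by the bilinear symbols $x\oti_X\zeta$, where
$x\in\tN\al_X(p)$ and $\zeta\in\al_X(q)L^2(M)$, with
\[
\ip{x\oti_X\zeta}{x'\oti_Y\zeta'}=\ip{\bE(x'^*x)\zeta}{\zeta'}.
\]
It is a normal $\tN$-$M$ bimodule in the evident way. Define
\[
S_Z(x\oti_X\zeta)=\al_Z(x)\oti_{ZX}\al_Z(\zeta).
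\]
The \emph{regular correspondence} is $K(M)=L^2(\R,K_0(M))$, with
\begin{gather*}
(x\xi y)(s)=\theta_{-s}(x)\xi(s)\theta_{-s}(y),\\
(S_X\xi)(s)=S_X(\xi(s)),\qquad (W_t\xi)(s)=\xi(s-t).
\end{gather*}
We write $K=K(\tQ)$.

\begin{lem}\label{lem:regular}
\begin{enumerate}
\item $K(M)$ is an $\tN$-$M$ correspondence.
\item Let $\zeta\in L^2(M)$ have left support $q$, and put
$\Omega=p\oti_\one\zeta$. Then
\begin{equation}\label{eq:Omega}
\ip{x(S_X\Omega)y}{\Omega}=\ip{\zeta\,\bE(px\al_X(p))\,y}{\zeta}.
\end{equation}
For $0\ne f\in C_c(\R)$, the vector $f\Omega$ generates $K(M)$.
\item $\bar K$ is isomorphic to the regular correspondence obtained by
exchanging $(N,p)$ and $(Q,q)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) From $\bE\al_Z=\al_Z\bE$ and \eqref{eq:trace} we get
\[
\ip{(S_Z\xi)y}{S_Z\xi'}=d(Z)\ip{\xi\phi_Z(y)}{\xi'}
\]
on $K_0(M)$. So $S_Z$ is well defined and bounded, and (C1) is clear.
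Bimodularity of $\bE$ gives $xT\oti_X\zeta=x\oti_YT\zeta$ for
$T\in\sD(X,Y)$. Hence, for $T\in\sD(Z,Z')$,
\[
T\al_Z(x)\oti_{ZX}\al_Z(\zeta)
=\al_{Z'}(x)\oti_{Z'X}T\al_Z(\zeta)
=\al_{Z'}(x)\oti_{Z'X}\al_{Z'}(\zeta)T.
\]
This is (C2). The formula for $S_Z^*$ follows from the remark after
\eqref{eq:SS}. All these relations pass to $K(M)$, because $\theta$ acts
on $\sD$ in the same way on both sides and fixes $\sC$. Faithfulness is
seen on the vectors $x\oti_\one\zeta$.

(2) Formula \eqref{eq:Omega} follows from $T\al_X(\zeta)=\zeta T$ for
$T\in\sD(X,\one)$. The vectors
$x(S_X\Omega)y=x\al_X(p)\oti_X\al_X(\zeta)y$ are total in $K_0(M)$. The
translates of $f$ are total in $L^2(\R)$. So the subcorrespondence
generated by $f\Omega$ contains all the functions
$s\mapsto g(s)\theta_{-s}(x)(S_X\Omega)\theta_{-s}(y)$ with
$g\in L^2(\R)$, and these are total.

(3) Let $\bE'$ be the analogue of $\bE$ for $(\tQ,q)$. For
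$y\in\al_X(q)\tQ$ and $y'\in\al_Y(q)\tQ$, we have
\[
\ip{x\oti_Xy}{x'\oti_Yy'}=\tau\big(\bE(x'^*x)\bE'(yy'^*)\al_Y(q)\big).
\]
For $U\in\sD(Y,Y)$ we have $\phi_Y(U)\in\cZ$. So \eqref{eq:trace} and
\eqref{eq:pq} give $\tau(U\al_Y(q))=\tau(U\al_Y(p))$. It follows that
$x\oti_Xy\mapsto y^*\oti_Xx^*$ is antiunitary. Apply it at each $s\in\R$.
\end{proof}

We also need to map $K$ into $K(M)$. Suppose that $z\in M$ and
$b\in\tQ_+$ satisfy $\tau_M(z^*yz)=\tau_{\tQ}(yb)$ for all $y\in\tQ_+$.
Then $\zeta\mapsto\zeta z$ is a bounded left $\tQ$-module map from
$L^2(\tQ)$ to $L^2(M)$. Put $(x\oti_X\zeta)z=x\oti_X\zeta z$, and
$(\xi z)(s)=\xi(s)\theta_{-s}(z)$ for $\xi\in K$. This product is
associative with all the module operations. The definitions give
\begin{equation}\label{eq:product}
\ip{\xi z}{\xi'z}=\ip{\xi b}{\xi'},\qquad
S_\ga(\xi z)=(S_\ga\xi)\ga(z).
\end{equation}

\section{Weak containment of the regular correspondence}\label{sec:weak}

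Let $M$ be a $\sD$-algebra extending $\tQ$. The \emph{coefficient} of a
vector $\xi$ in an $\tN$-$M$ correspondence is the function
\[
\om_\xi(x,y,\ga)=\ip{x(S_\ga\xi)y}{\xi}.
\]
Consider the Borel functions $\om$ on $\tN\times M\times\Gamma$ which are
bounded when $x,y$ stay bounded and $\ga$ stays in a compact set. Give
this space the weak topology defined by the functionals
\[
\om\mapsto\int\om(x_\ga,y_\ga,\ga)\,dm(\ga).
\]
Here $m$ is a finite measure with compact support, possibly a point mass,
and $x_\ga,y_\ga$ are bounded Borel fields.

For a correspondence $H$, let $\sP(H)$ be the closure of the convex cone
$\{\om_\xi\mid\xi\in H\oti\ell^2\}$. It has two permanence properties.
\begin{enumerate}
\item[(P1)] It is closed under pointwise limits of sequences which are
uniformly bounded on the sets above.
\item[(P2)] Let $\xi$ be a vector in any correspondence, with
$\om_\xi\in\sP(H)$. Then $\om_{\xi'}\in\sP(H)$ for every $\xi'$ in the
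subcorrespondence generated by $\xi$.
\end{enumerate}
Property (P1) is dominated convergence. For (P2), let $\xi'$ be a finite
sum of vectors $x(S_\ga\xi)y$. Then (C1)--(C3) express $\om_{\xi'}$ as the
image of $\om_\xi$ under a continuous linear map which does not depend on
the correspondence. That map preserves $\sP(H)$. Norm limits of such sums
are covered by (P1).

\begin{thm}\label{thm:weak}
For every $\tN$-$M$ correspondence $H$ and every $\xi\in K(M)$, one has
$\om_\xi\in\sP(H)$.
\end{thm}
\begin{proof}
We may assume $H\cong H\oti\ell^2$. Throughout, $\ga=(X,t)$. For
$\xi\in H$, put $\om_\xi^0(x,y,\ga)=\om_\xi(xP_X,y,\ga)$.

\textbf{Step 1.} We show that $\om^0_\xi\in\sP(H)$.

Let $\Sigma$ be the set of families $\kappa=(\kappa_X)_X$ of contractions
in $N$ such that $\om\mapsto\om(x\kappa_X,y,\ga)$ preserves $\sP(H)$. It
is a convex semigroup. Let $(c_n)$ be a centralizing sequence of unitaries
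in $N$. After passing to a subsequence, $c_n^*\al_X(c_n)$ converges weakly
to some $\kappa_X$ for every $X$. Then $c_n^*x\al_X(c_n)\to x\kappa_X$
weakly for $x\in\tN$. Since $\theta$ fixes $c_n$,
\[
\om_{c_n\xi}(x,y,\ga)\to\om_\xi(x\kappa_X,y,\ga).
\]
Thus $\kappa\in\Sigma$. By Lemma \ref{lem:central}, $(P_X)_X$ is the
projection onto the vectors fixed by all the $\kappa$ obtained in this
way. By the mean ergodic theorem for semigroups of contractions,
$(P_X)_X$ is the strong limit of a sequence in $\Sigma$. Now use (P1).

\textbf{Step 2.} We show that $e^{irt}\om^0_\xi\in\sP(H)$ for $r\in\R$.

By (F2), take $w_n\in U(N)$ with $\Ad w_n\to\si_r^\vph$. The unitaries
$v_n=\vph^{-ir}w_n$ are centralizing in $\tN$, and
$\theta_t(v_n)=e^{irt}v_n$. For $V\in\sD(\one,X)$,
\[
v_n^*x\al_X(v_n)V=v_n^*xVv_n\to xV\quad\mbox{strongly}.
\]
Hence $v_n^*xP_X\al_X(v_n)\to xP_X$ strongly, and
$\om^0_{v_n\xi}\to e^{irt}\om_\xi^0$.

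\textbf{Step 3.} For $\eta\in H$ and $f\in C_c(\R)$, we show that $\sP(H)$
contains the function
\begin{equation}\label{eq:induced}
e^{-t/2}\int f(s-t)\overline{f(s)}\,
\om^0_\eta(\theta_{-s}(x),\theta_{-s}(y),X)\,ds.
\end{equation}

Put $\xi_r=\int f(s)e^{irs}W_s\eta\,ds$. Then
$e^{irt}W_t\xi_r=\int f(s-t)e^{irs}W_s\eta\,ds$. By the Plancherel
theorem, $\int\|\xi_r\|^2dr<\infty$, and \eqref{eq:induced} equals
\[
\frac1{2\pi}\int e^{irt}\om^0_{\xi_r}(x,y,\ga)\,dr.
\]
This integral lies in the closed convex cone $\sP(H)$, by Step 2 and the
theorems of Fubini and Hahn--Banach.

\textbf{Step 4.} Take $\zeta$, $\Omega$ and $f$ as in
Lemma \ref{lem:regular}(2). The right action on $pH$ is faithful and has
infinite multiplicity. So there is $\eta\in pH$ with
$\ip{\eta y}{\eta}=\ip{\zeta y}{\zeta}$ for all $y\in M$. For $u\in U(A)$,
\[
\om^0_{u^*\eta}(x,y,X)=\ip{ux\al_X(u^*)P_X(S_X\eta)y}{\eta}.
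\]
Apply the sequence of averages defining $\bE$, and put
$T=\bE(px\al_X(p))$. Since $TP_X=T$, the limit is
\[
\ip{T(S_X\eta)y}{\eta}=\ip{\eta Ty}{\eta}=\ip{x(S_X\Omega)y}{\Omega},
\]
by (C2) and \eqref{eq:Omega}. So the corresponding averages of
\eqref{eq:induced} converge pointwise to $\om_{f\Omega}$. The theorem
follows from (P1), (P2) and Lemma \ref{lem:regular}(2).
\end{proof}

\section{Almost invariant projections}\label{sec:folner}

From here to the end of \S\ref{sec:int}, $H$ denotes $K\oti\ell^2$. By
Lemma \ref{lem:commutant}, $\End(H_{\tQ})$ is a $\sD$-algebra extending
$\tN$. This section is devoted to the following result.

\begin{thm}\label{thm:folner}
There are projections $e_n\le p$ in $\End(H_{\tQ})$ such that
\begin{enumerate}
\item $\tau(e_nx)=\tau_{\tN}(px)$ for all $x\in\tN$;
\item $\|\ga(e_n)x-xe_n\|_2\to0$ for all $\ga\in\Gamma$ and
$x\in\ga(p)\tN p$.
\end{enumerate}
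\end{thm}

The first lemma provides the room needed to turn a density into a
projection.

\begin{lem}\label{lem:split}
There is a $\sD$-algebra $L$ extending $\tN$ such that
\[
L\oti L^\infty(\R_+)\subset\End(H_{\tQ}).
\]
Here the trace restricts to $\tau\oti ds$, and $\ga$ restricts to
$\ga\oti\id$.
\end{lem}
\begin{proof}
The subfactor $\sR_0\subset Q$ commutes with $q$. Let it act on $K_0(\tQ)$
by
\[
r(x\oti_X\zeta)=x\oti_X\al_X(r)\zeta,
\]
and pointwise on $K$. This is a normal representation. It commutes with
both module actions and with all $S_\ga$. So
$\sR_0\subset\End(K_{\tQ})$ is fixed by $\Gamma$. Its relative commutant
$L$ is $\Gamma$-invariant and contains $\tN$.

We check that $\tau$ is semifinite on $L$. For $f\in C_c(\R)$ and
$x\in\tN\al_X(p)$, define $J\colon L^2(\tQ)\to K$ by
\[
(J\zeta)(s)=f(s)\,x\oti_X\al_X(q)\theta_{-s}(\zeta).
\]
This is a bounded right module map. Since $\theta$ fixes $\sR_0$, we have
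$J\al_X(r)=rJ$. Let $q'\in\tQ_0$ be a projection of finite trace. Then
$J\al_X(q')J^*$ belongs to $L$, and its trace is
$\tau(J^*J\al_X(q'))<\infty$. The ranges of these operators are total
in $K$, so $\tau|_L$ is semifinite.

Since $\sR_0$ is a finite factor, $L\vee\sR_0\cong L\oti\sR_0$ with the
product trace. Finally, $\End(H_{\tQ})=\End(K_{\tQ})\oti B(\ell^2)$, and
$\sR_0\oti B(\ell^2)$ contains $(L^\infty(\R_+),ds)$.
\end{proof}

\begin{lem}\label{lem:expectation}
There is a conditional expectation $E\colon L\to\tN$, not necessarily
normal, which commutes with every $\al_Y$ and $\phi_Y$.
\end{lem}
\begin{proof}
Injectivity gives a conditional expectation $E_0\colon L\to\tN$. Each
$E_X=\phi_XE_0\al_X$ is again one. For $X,Y,Z\in\Irr(\sC)$ and $b\in L$,
put
\[
\Theta_{X,Z}(b)=\sum_{V\in\ONB(Y,\bar XZ)}V^*\al_{\bar X}(E_0\al_Z(b))V.
\]
This map is completely positive, and its norm is the multiplicity
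$N_{XY}^Z$ of $Z$ in $XY$.

By Frobenius reciprocity, $\sC(Y,\bar XZ)$ has the following two
orthogonal bases:
\begin{itemize}
\item $\al_{\bar X}(U^*)R_X$ with $U\in\ONB(Z,XY)$, of squared norm
$d(Z)/(d(X)d(Y))$;
\item $U^*\al_Y(R_Z)$ with $U\in\ONB(\bar X,Y\bar Z)$, of squared norm
$d(X)/(d(Y)d(Z))$.
\end{itemize}
Decomposing $\al_{XY}$ and $\al_{Y\bar Z}$ respectively, we obtain
\begin{align*}
d(X)^2E_X\al_Y&=\sum_Z\frac{d(X)d(Z)}{d(Y)}\Theta_{X,Z},\\
d(Z)^2\al_YE_Z&=\sum_X\frac{d(X)d(Z)}{d(Y)}\Theta_{X,Z}.
\end{align*}
Let $E_\cK=|\cK|^{-1}\sum_{X\in\cK}d(X)^2E_X$. In
$E_\cK\al_Y-\al_YE_\cK$ the terms with $X,Z\in\cK$ cancel. Therefore
\[
\|E_\cK\al_Y-\al_YE_\cK\|
\le|\cK|^{-1}\big(|\cK Y\setminus\cK|+|\cK\bar Y\setminus\cK|\big).
\]
A point-weak$^*$ cluster point of the $E_\cK$ along F\o lner sets commutes
with all $\al_Y$, and hence with all $\phi_Y$.
\end{proof}

\begin{lem}\label{lem:density}
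There are $h_n\in L^1(pLp)_+$ such that $\tau(h_nx)=\tau_{\tN}(px)$ for
$x\in\tN$, and $\|\ga(h_n)x-xh_n\|_1\to0$ for all $\ga\in\Gamma$ and
$x\in\ga(p)\tN p$.
\end{lem}
\begin{proof}
In this proof $\tau$ is the trace of $\tN$, and $a,b$ denote square
integrable elements of $\tN$. Let $\sW$ be the convex set of normal
weights on $L$ which extend $\tau$. For $\psi\in\sW$, put
$\psi^\ga=\psi\circ\ga^\dagger\in\sW$ and
$\psi_{a,b}=\psi(b^*\cdot a)\in L_*$. Then
\begin{equation}\label{eq:CS}
\|\psi_{a,b}\|\le\|a\|_2\|b\|_2.
\end{equation}
We will find a sequence $\psi_n\in\sW$ such that, for all $a,b,\ga$ and
$x\in\tN$,
\begin{equation}\label{eq:asym}
\|(\psi_n)_{ax,b}-(\psi_n)_{a,bx^*}\|\to0,\qquad
\|(\psi_n^\ga)_{a,b}-(\psi_n)_{a,b}\|\to0.
\end{equation}
This suffices. Indeed, let $h_n$ be the density of $\psi_n(p\cdot p)$. For
$x\in\ga(p)\tN p$, the elements $\ga(h_n)x$ and $xh_n$ are the densities
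of $(\psi_n^\ga)_{\ga(p),x^*}$ and $(\psi_n)_{x,p}$.

\textbf{Step 1.} Take a net of normal positive functionals $\chi_i$ on
$pLp$ converging weak$^*$ to $\tau\circ E$. By convexity we may assume
that $\chi_i|_A=\tau(k_i\,\cdot)$ with $\|k_i-p\|_1\to0$. Put
$g_i=\min(1,k_i^{-1/2})\in A$. Replace $\chi_i$ by the sum of
$\chi_i(g_i\cdot g_i)$ and a normal positive extension of
$\tau((p-g_i^2k_i)\,\cdot)$. Since $\tau(k_i(p-g_i)^2)\le\|k_i-p\|_1$, the
change tends to $0$ in norm. So we may assume that $\chi_i|_A=\tau$.

Choose $v_k\in\tN$ with $v_k^*v_k=p$ and $\sum_kv_kv_k^*=1$. Put
$p_m=\sum_{k\le m}v_kv_k^*$ and
$\psi_i=\sum_k\chi_i(v_k^*\cdot v_k)\in\sW$. If $a,b\in\tN\al_X(p_m)$ and
$z\in L$, then $\phi_X(b^*za)\in p_mLp_m$. Hence
\[
(\psi_i^X)_{a,b}(z)\to d(X)\tau(E\phi_X(b^*za))=\tau(b^*E(z)a).
\]
By \eqref{eq:CS}, this convergence holds for all $a,b$. So both
differences in \eqref{eq:asym} tend weakly to $0$ in $L_*$ when $\ga=X$.
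By Mazur's theorem, separability and \eqref{eq:CS}, there is a sequence
$\psi_n\in\sW$ satisfying \eqref{eq:asym} for all $\ga\in\Ob(\sC)$.

\textbf{Step 2.} Put $\psi_{n,l}=(2l)^{-1}\int_{-l}^l\psi_n^s\,ds\in\sW$.
For fixed $l$, the sequence $(\psi_{n,l})_n$ has the properties just
obtained, by dominated convergence. In addition,
\[
\|(\psi_{n,l}^t)_{a,b}-(\psi_{n,l})_{a,b}\|\le l^{-1}|t|\,\|a\|_2\|b\|_2.
\]
A diagonal sequence $(\psi_{n(l),l})_l$ then satisfies \eqref{eq:asym} for
$\ga=X$ and for $\ga=t$. It therefore does so for all $\ga$.
\end{proof}

\noindent$\bullet$ \textit{Proof of Theorem \ref{thm:folner}.}

For $h\in L^1(L)_+$, let $e(h)\in L\oti L^\infty(\R_+)$ be the projection
$s\mapsto1_{(s,\infty)}(h)$. Then $\tau(e(h)x)=\tau(hx)$ for $x\in L$, and
$e(\ga(h))=\ga(e(h))$. Connes' joint distribution argument
\cite[\S I]{Co76} and the Powers--St\o rmer inequality give
\begin{align*}
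\|e(h)-e(k)\|_2^2&\le\|h^{1/2}-k^{1/2}\|_2\|h^{1/2}+k^{1/2}\|_2\\
&\le\|h-k\|_1^{1/2}\big(\|h\|_1^{1/2}+\|k\|_1^{1/2}\big).
\end{align*}
Put $e_n=e(h_n)$. Then (1) holds.

For (2), consider $k_n=\ga(h_n)\oplus h_n\in L^1(M_2(L))$. It
asymptotically commutes with $x\oti e_{12}$. Hence it does so with each
unitary $u$ in the unital C$^*$-algebra generated by $x\oti e_{12}$. Since
$e(uk_nu^*)=ue(k_n)u^*$, the inequality above gives
$\|[u,e(k_n)]\|_2\to0$. Taking linear combinations, we obtain (2).
\hfill$\Box$

\section{Intertwining argument}\label{sec:int}

\subsection{Contractions associated with tracial vectors}
Call $\xi\in H$ \emph{tracial} if
\[
\ip{x\xi}{\xi}=\tau(px),\qquad\ip{\xi y}{\xi}=\tau(qy)
\qquad(x\in\tN,\ y\in\tQ).
\]
By \eqref{eq:SS}, $S_\ga\xi$ then has the same property for $\ga(p)$ and
$\ga(q)$. So we can define contractions
\[
\Phi_\ga^\xi\colon\ga(p)L^2(\tN)p\to\ga(q)L^2(\tQ)q,\qquad
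\ip{\Phi_\ga^\xi x}{y}=\ip{x\xi}{(S_\ga\xi)y}.
\]
Let $\lambda$ be the sum of the counting measure on $\Ob(\sC)\times\{0\}$
and the Lebesgue measure on $\{\one\}\times\R$. Taking direct integrals
over $(\Gamma,\lambda)$, we get separable Hilbert spaces $\cX$, $\cY$ and
a contraction $\Phi^\xi\colon\cX\to\cY$. Let $\sS$ be the set of all these
contractions.

We have $\Phi^{\bar\xi}=(\Phi^\xi)^*$. By Lemma \ref{lem:regular}(3),
exchanging $N$ and $Q$ therefore replaces $\sS$ by $\sS^*$.

We use the following theorem of Haagerup \cite[Theorem 2.3]{Ha89}.

\begin{thm}\label{thm:Haagerup}
For every $\vep>0$ there is $\de_0(\vep)>0$ with the following property.
Let $\si,\rho$ be unit vectors in a normal Hilbert bimodule over any von
Neumann algebra $A$. Suppose that $a_j\in A$ satisfy
\[
\sum_ja_j^*a_j=\sum_ja_ja_j^*=1,\qquad
\sum_j\|a_j\si-\rho a_j\|^2<\de_0(\vep).
\]
Then there is $u\in U(A)$ with $\|u\si-\rho u\|^2<\vep$.
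\end{thm}

\begin{prop}\label{prop:step}
\begin{enumerate}
\item There are $\Phi_n\in\sS$ with $\Phi_n\Phi_n^*\to1$ strongly.
\item For every $\vep>0$ there is $\de>0$ with the following property. Let
$x\in\cX^k$ and $y\in\cY^k$ be unit vectors such that
$\re\ip{\Phi x}{y}>1-\de$ for some $\Phi\in\sS$. Then the sequence in (1)
can be chosen with $\re\ip{\Phi_nx}{y}>1-\vep$ for all $n$.
\end{enumerate}
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:commutant} and Theorem \ref{thm:folner} to $\bar H$.
We obtain a $\sD$-algebra $M$ extending $\tQ$ such that $H$ is an
$\tN$-$M$ correspondence, and the right action of $M$ is the commutant of
$\tN$. We also obtain projections $e_n\le q$ in $M$ with
$\tau_M(e_n\,\cdot)|_{\tQ}=\tau(q\,\cdot)$ and
\begin{equation}\label{eq:folner}
\|\ga(e_n)y-ye_n\|_2\to0\qquad(y\in\ga(q)\tQ q).
\end{equation}
The left side is at most $2\|y\|_2$. So for a bounded, compactly supported
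field $(y_\ga)$, it also tends to $0$ in $L^2(\lambda)$.

(1) Identify $\bar H$ with $L^2(\tN)$ and the algebra $M$ with $\tN$. By
\eqref{eq:pq}, $e_n$ and $p$ are equivalent. A partial isometry between
them gives a vector $\eta_n\in pHe_n$ with the following properties:
\begin{itemize}
\item $\eta_n$ implements $\tau(p\,\cdot)$ on $\tN$ and
$\tau_M(e_n\,\cdot)$ on $M$;
\item $\tN\eta_n$ is dense in $He_n$;
\item $a\eta_n=\eta_n\iota_n(a)$ for a trace preserving isomorphism
$\iota_n\colon A\to e_nMe_n$.
\end{itemize}
Let $u_n\in U(A)$ be arbitrary. Then $u_n\eta_n$ is tracial, and we put
$\Phi_n=\Phi^{u_n\eta_n}$. For $y\in\ga(q)\tQ q$,
\[
\|y\|_2^2-\|\Phi_{n,\ga}^*y\|_2^2
=\|(S_\ga(u_n\eta_n))y(1-e_n)\|^2
\le\|\ga(e_n)y-ye_n\|_2^2.
\]
Hence $\Phi_n\Phi_n^*\to1$ strongly, for every choice of the $u_n$.

(2) We may assume $\vep<1$. By density, it suffices to treat bounded,
compactly supported fields $x=(x_{i,\ga})$ and $y=(y_{i,\ga})$. Take
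$\de=\min(\vep,\de_0(\vep))/2$. On any correspondence, consider the
bounded real quadratic form
\[
c(\zeta)=\re\sum_{i=1}^k\int
\ip{x_{i,\ga}\zeta}{(S_\ga\zeta)y_{i,\ga}}\,d\lambda(\ga).
\]
It is a continuous real linear function of $\om_\zeta$. By assumption,
$c(\xi)>1-\de$ for some tracial $\xi\in H$.

Consider the vector $\xi e_n\in K(M)\oti\ell^2$, where the product is the
one in \eqref{eq:product}. By that formula, $\xi e_n$ implements
$\tau(p\,\cdot)$ on $\tN$ and $\tau_M(e_n\,\cdot)$ on $M$, and
\[
|c(\xi e_n)-c(\xi)|^2\le
\sum_i\int\|\ga(e_n)y_{i,\ga}-y_{i,\ga}e_n\|_2^2\,d\lambda(\ga)\to0.
\]
After discarding finitely many terms, $c(\xi e_n)>1-\de$ for all $n$. Fix
$n$ and drop it from the notation.

By Theorem \ref{thm:weak}, $\om_{\xi e}\in\sP(H)$. We may cut the
approximating vectors by $p$ and $e$, and $A\eta$ is dense in $pHe$. So
$(p,p,c(\xi e))$ lies in the weak closure, in
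$L^1(A)\oplus L^1(A)\oplus\R$, of the convex set of triples
\[
\Big(\sum_ja_ja_j^*,\ \sum_ja_j^*a_j,\ \sum_jc(a_j\eta)\Big).
\]
Here $(a_j)$ runs over the finite families in $A$. By Mazur's theorem,
$(p,p,c(\xi e))$ lies in the norm closure.

We now make the first two entries exact. Call them $h$ and $h'$. Replace
$a_j$ by $ga_jg'$, where $g=\min(1,h^{-1/2})$ and $g'=\min(1,h'^{-1/2})$.
Both sums are then at most $p$, and
\[
\sum_j\|ga_jg'-a_j\|_2^2\le2\|h-p\|_1+2\|h'-p\|_1.
\]
The two remainders have the same center valued trace. So they are of the
form $\sum b_ib_i^*$ and $\sum b_i^*b_i$ for one sequence $b_i\in A$
\cite{KP}. Since their trace is small, adjoining the $b_i$ changes the
third entry only slightly. Thus we obtain a countable family with
\[
\sum_ja_ja_j^*=\sum_ja_j^*a_j=p,\qquad \sum_jc(a_j\eta)>1-\de.
\]

Make $\bigoplus_{i=1}^k\int^\oplus\ga(p)He\,d\lambda(\ga)$ into an
$A$-$A$ bimodule, letting $a$ act by $\ga(a)$ on the left and by
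$\iota(a)$ on the right. Put
\[
\rho=(x_{i,\ga}\eta)_{i,\ga},\qquad
\si=((S_\ga\eta)y_{i,\ga}e)_{i,\ga}.
\]
Then $\|\rho\|=1$, $\|\si\|\le1$ and $c(a\eta)=\re\ip{\rho a}{a\si}$. The
Cauchy--Schwarz inequality gives $\|\si\|>1-\de$. For
$\si'=\si/\|\si\|$, we have $\sum_j\|a_j\si'-\rho a_j\|^2<2\de$. By
Theorem \ref{thm:Haagerup}, there is $u\in U(A)$ with
$\|u\si'-\rho u\|^2<\vep$. Therefore
\[
c(u\eta)>(1-\de)(1-\vep/2)>1-\vep.
\]
We take this $u$ as $u_n$.
\end{proof}

\begin{lem}\label{lem:unitary}
Some sequence in $\sS$ converges strongly to a unitary
$\Phi\colon\cX\to\cY$.
\end{lem}
\begin{proof}
Say that a contraction $\Psi$ is $\de$-isometric on a set $\cF$ if
$\|\Psi x\|^2\ge\|x\|^2-\de$ for $x\in\cF$. Given a finite
$\cF\subset\cX$ and $\vep>0$, there is $\de(\cF,\vep)\in(0,\vep)$ with the
following property. If $\Psi\in\sS$ is $\de(\cF,\vep)$-isometric on $\cF$,
then there are $\Phi_n\in\sS$ with $\Phi_n\Phi_n^*\to1$ and
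$\|\Phi_nx-\Psi x\|<\vep$ for $x\in\cF$. This is
Proposition \ref{prop:step}(2), applied to the normalizations of
$(x)_{x\in\cF}$ and $(\Psi x)_{x\in\cF}$. This statement and
Proposition \ref{prop:step}(1) also hold for $\sS^*$.

Using them alternately, choose $\Psi_n$ in $\sS$ for odd $n$ and in
$\sS^*$ for even $n$. At the same time, choose finite sets $\cF_n$ in the
unit ball of the domain of $\Psi_n$, such that:
\begin{itemize}
\item $\cF_{n+1}\supset\cF_{n-1}\cup\Psi_n\cF_n$, and the odd and the even
$\cF_n$ have dense unions in the respective unit balls;
\item $\Psi_n$ is $\de(\cF_n,4^{-n})$-isometric on $\cF_n$;
\item $\|\Psi_{n+1}^*x-\Psi_nx\|<4^{-n}$ for $x\in\cF_n$.
\end{itemize}
For $x\in\cF_n$ and $y=\Psi_nx$, we have
\[
\re\ip{\Psi_{n+2}x}{y}\ge\re\ip{x}{\Psi_{n+1}y}-4^{-n-1}
\ge\|y\|^2-2\cdot4^{-n}.
\]
Hence $\|\Psi_{n+2}x-\Psi_nx\|^2\le5\cdot4^{-n}$. So $(\Psi_{2n+1})$ and
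$(\Psi_{2n})$ converge strongly to isometries. By the third condition,
these isometries are adjoint to each other.
\end{proof}

\subsection{Passage to the limit}\mbox{}

\noindent$\bullet$ \textit{Proof of Theorem \ref{thm:main}.}

It remains to show that $F$ is induced by a cocycle conjugacy. Take
tracial vectors $\xi_n$ with $\Phi^{\xi_n}\to\Phi$ as in
Lemma \ref{lem:unitary}. The limit is decomposable. After passing to a
subsequence, $\Phi_\ga^{\xi_n}$ converges strongly to a unitary
$\Phi_\ga$ for $\lambda$-almost every $\ga$. Call these $\ga$ \emph{good}.
Every $X\in\Ob(\sC)$ is good.

\textbf{Step 1.} We construct a limit correspondence.

Let $\xi=(\xi_n)$ in a Hilbert space ultrapower of $H$. The algebraic
relations (C1)--(C3) hold there, and $\xi$ is tracial. So the closed
linear span $H_0$ of $\tN\xi\tQ$ is a separable, normal and faithful
bimodule.

For good $\ga$, we have $\ip{x\xi}{(S_\ga\xi)y}=\ip{\Phi_\ga x}{y}$. The
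maps $x\mapsto x\xi$ and $y\mapsto(S_\ga\xi)y$ are isometric, and
$\Phi_\ga$ is unitary. Therefore
\begin{equation}\label{eq:ranges}
\overline{\ga(p)\tN\xi}=\overline{(S_\ga\xi)\tQ q}.
\end{equation}
The vector $S_\ga\xi$ defines a normal functional on $\tQ$, and $q$ has
central support $1$. So \eqref{eq:ranges} implies $S_\ga\xi\in H_0$, and
hence $S_\ga H_0\subset H_0$.

The $t$ with $S_tH_0\subset H_0$ form a conull subsemigroup of $\R$, which
must be $\R$. For good $t$, the matrix coefficients of $W_t|_{H_0}$ are
expressed through $\Phi_t$, so they are measurable. As $H_0$ is separable,
$W|_{H_0}$ is strongly continuous. Thus $H_0$ is a correspondence.

\textbf{Step 2.} We read off the cocycle conjugacy.

Apply Lemma \ref{lem:commutant} to $H_0$, obtaining $\pi\colon\tN\to\tQ$
and the $u_\ga$. For $\ga=\one$, \eqref{eq:ranges} gives
$pH_0q=\overline{A\xi}=\overline{\xi B}$. So $A$ and $B$ are each other's
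commutants on $pH_0q$. Since $p$ and $q$ have central support $1$, $\pi$
is onto. As an element of $L^2(\tQ)$, the vector $\xi$ is a partial
isometry from $q$ to $\pi(p)$. Hence $\tau(\pi(a))=\ip{a\xi}{\xi}=\tau(a)$
for $a\in A$, and $\pi$ preserves the traces.

The $\theta$-cocycle $(u_t)$ is a coboundary, by the stability of trace
scaling flows \cite{CT}. After changing the identification
$H_0\cong L^2(\tQ)$, we may therefore assume $u_t=1$. By
\eqref{eq:cocycle}, $\pi$ now commutes with $\theta$, and
$u_X=u_{(X,t)}=\theta_t(u_X)$. So $\pi(N)=Q$ and $u_X\in Q$.

Being trace preserving and $\theta$-equivariant, $\pi$ is the canonical
extension of $\pi|_N$. Recall that the two invariants were identified
through $F$. Then \eqref{eq:cocycle} says that $(\pi|_N,(u_X)_X)$ is a
cocycle conjugacy inducing $F$.
\hfill$\Box$

\section{Appendix}\label{sec:app}

\subsection{Algebras with center}\label{sec:center}
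We finish the proof of Lemma \ref{lem:central} in case (b). Let $P$ be the
projection considered there, and put
\[
\cI_X=\{T\in\tN\mid Tx=\al_X(x)T\mbox{ for all }x\in N\}.
\]
The inequality $P\le P_X$ follows from the next two lemmas.

\begin{lem}
$P$ is a join of range projections of elements of $\cI_X$.
\end{lem}
\begin{proof}
Constant sequences show that $\al_X(z)P=zP$ for $z\in Z(N)$. So
$\rho=\al_X(\cdot)P$ and $\phi_X|_{PNP}$ are $Z(N)$-linear. They decompose
along the central decomposition $N=\int^\oplus N(w)\,dw$. Where
$P(w)\ne0$, this projection is equivalent to $1$, and we may regard
$\rho_w$ as an endomorphism of $N(w)$. It has finite index, because
$\al_X\phi_X(a)\ge d(X)^{-2}a$ for $a\ge0$.

Suppose that $\rho_w$ fails to be centrally trivial on a non-null set. Fix
a faithful normal state $\vph=\int^\oplus\vph_w\,dw$, and a sequence of
measurable fields which is dense in each $N(w)_*$. Then there are $\vep>0$
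and a non-null set of $w$ with the following property. For every $n$, some
$c\in U(N(w))$ commutes within $1/n$ with the first $n$ fields and
satisfies $\|(\rho_w(c)-c)P(w)\|_{\vph_w}\ge\vep$. Select such unitaries
measurably, and extend them by $1$. The result is a centralizing sequence
in $N$ which contradicts the definition of $P$.

So (F3) applies almost everywhere. It gives isometries $V_i(w)$ in the
core of $N(w)$ with $V_i(w)x=\rho_w(x)V_i(w)$ and
$\sum_iV_i(w)V_i(w)^*=P(w)$. A second measurable selection produces the
required elements of $\cI_X$.
\end{proof}

The next argument is modelled on the proof in \cite{HLS} that ergodic
actions of compact groups are tracial.

\begin{lem}
If $\sC$ has subexponential dimension growth, then $\cI_X=\sD(\one,X)$.
\end{lem}
\begin{proof}
Fix a faithful normal state $\vph$ on $N$. The formula
$\varsigma_t(T)=\al_X(\vph^{it})T\vph^{-it}$ defines a flow of isometries
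on $\cI_X$. It commutes with $\theta$, and its fixed space is
$\sD(\one,X)$. Let $\cI_X^a$ be its spectral subspace for $[a,\infty)$,
with the convention that $\varsigma_t(T)=e^{iat}T$ has spectrum $\{a\}$.

The space $\cI_X^a$ is a weakly closed, $\theta$-invariant right
$\cZ$-module. For $T,T'\in\cI_X$, we have $T^*T'\in N'\cap\tN=\cZ$ by
\cite{CT}. By polar decomposition and patching, $\cI_X^a$ contains a
partial isometry $V$ whose support $z=V^*V$ is the largest possible. Then
$z$ is fixed by $\theta$, so $z\in Z(N)$.

Suppose that $\cI_X^a\ne0$, and put $f_s=1_{[e^s,\infty)}(\vph)$. The
spectral condition gives $Vf_0V^*\le\al_X(zf_a)$. Taking traces, we get
$\tau(zf_0)\le d(X)e^{-a}\tau(zf_0)$. Since $0<\tau(zf_0)<\infty$,
\begin{equation}\label{eq:growth}
\cI_X^a\ne0\quad\Longrightarrow\quad e^a\le d(X).
\end{equation}
Define $V_1=V$ and $V_n=\al_X(V_{n-1})V$. Then $V_n\in\cI_{X^n}^{na}$ and
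$V_n^*V_n=z\neq0$. So $\cI_Y^{na}\ne0$ for some simple $Y\prec X^n$. By
\eqref{eq:growth}, $e^{na}\le d(Y)$. The growth assumption forces $a\le0$.

Finally, $T\mapsto\al_{\bar X}(T^*)R_X$ is an injective conjugate linear
map $\cI_X\to\cI_{\bar X}$ commuting with $\varsigma$. It reverses
spectra, so there is no negative spectrum either. Hence $\varsigma$ is
trivial.
\end{proof}

\subsection{Actions of compact Kac algebras}\mbox{}

\noindent$\bullet$ \textit{Proof of Theorem \ref{thm:compact}.}

We may assume that both actions are dominant. We must show that they are
conjugate if their invariants are isomorphic.

The category $\sC=\Rep\bG$ is amenable \cite[\S2.7]{NT}. For a compact
group it also has subexponential dimension growth. Indeed, let $m=d(X)$.
Each simple summand of $X^n$ is contained in an irreducible representation
of $U(m)$ whose Young diagram has $n$ boxes. By Weyl's formula, its
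dimension is at most $(n+1)^{m(m-1)/2}$.

Let $\de$ be a dominant action on $M$, and let $N=M^\de$. Choose the
isometries so that $V_{ij}^{XY}=V_i^XV_j^Y$. Then
\[
\al_X(x)=\sum_iV_i^XxV_i^{X*},\qquad
T^\al=\sum_{i,j}T_{ij}V_i^YV_j^{X*}
\]
define an action of $\sC$ on $N$, and $(M,\de)$ is its crossed product in
the sense of Roberts \cite{Ro}. The algebra $N$ is injective, being the
range of the Haar expectation $E$.

We have $\phi_X=d(X)^{-1}\sum_iV_i^{X*}\cdot V_i^X$. This formula defines
a map on $M$, which commutes with $E$ because the Haar state is tracial.
Hence
\[
\sum_iV_i^X(\vph\circ E)^{it}V_i^{X*}=(d(X)\,\vph\circ\phi_X\circ E)^{it}.
\]
So $\tal_X$ is given on $\tN$ by the same formula as $\al_X$.

It follows that $T\mapsto[T_{ij}]:=[V_i^{Y*}TV_j^X]$ embeds
$(\tal_X,\tal_Y)$ into the matrices over $\cA$. A matrix lies in the image
exactly when $\sum V_i^YT_{ij}V_j^{X*}$ is fixed by $\widetilde\de$. This
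condition involves only $X$, $Y$ and $\widetilde\de|_\cA$. Under this
embedding:
\begin{itemize}
\item compositions, adjoints and $\theta$ become the usual matrix
operations, and morphisms of $\sC$ become scalar matrices;
\item $1_Z\oti T$ becomes $1_Z\oti[T_{ij}]$;
\item $T\oti1_Z$ becomes $[\mu_Z(T_{ij})]$.
\end{itemize}
So an isomorphism $\Inv(\de^1)\cong\Inv(\de^2)$ gives an isomorphism
between the invariants of the two actions of $\sC$.

Theorem \ref{thm:main} provides a cocycle conjugacy $(\pi,u)$. It extends
to the crossed products by sending $V_i^X\in M_1$ to $u_XV_i^X\in M_2$.
This isomorphism intertwines $\de^1$ and $\de^2$.
\hfill$\Box$

\end{document}
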